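\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ind}{\operatorname{ind}_{\ell^1}}
\newcommand{\Kg}{K^{\mathrm{geo}}}

\begin{document}
\title[Relative assembly with $\ell^1$-coefficients]
{Relative assembly with $\ell^1$-coefficients\\ and positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

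\begin{abstract}
We show that all relative higher $\widehat A$-genera of a compact spin manifold with boundary vanish if it has a collared metric of positive scalar curvature. Nothing is assumed about the fundamental groups or the homomorphism between them. This follows from an injectivity theorem: for every homomorphism, an $\ell^1$-version of the relative index detects relative $K$-homology rationally. In particular, the Bost assembly map for free actions is rationally injective for every group. The corresponding statement for maximal $C^*$-algebras, the strong relative Novikov property of Deeley and Goffeng, is shown to fail for a homomorphism from a torsion-free hyperbolic group onto $\Z^3$.
\end{abstract}

\maketitle

\section{Introduction}

We study the topological information carried by the relative higher index of a manifold with boundary. Our starting point is the geometric assembly map of Deeley and Goffeng \cite{DG}. By a theorem of Kubota \cite{Kub}, it agrees with the analytic map of Chang, Weinberger and Yu \cite{CWY}. We first recall this map and then state three results.

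Let $\phi:\Gamma_1\to\Gamma_2$ be a homomorphism of discrete groups. A cycle for the relative $K$-homology $\Kg_*(B\phi)$ is a triple $(W,E,(f,f_\partial))$. Here $W$ is a compact spin$^c$-manifold with boundary, $E\to W$ is a vector bundle, and the maps $f:W\to B\Gamma_2$ and $f_\partial:\partial W\to B\Gamma_1$ satisfy $f|_{\partial W}=B\phi\circ f_\partial$. The class of a cycle is torsion if and only if the numbers
\begin{equation}\label{genera}
\int_W (f,f_\partial)^*\nu\wedge\ch(E)\wedge\Td(W),\qquad \nu\in H^*(B\phi),
\end{equation}
all vanish. When $W$ is spin and $E$ is the trivial line bundle, they are the \emph{relative higher $\widehat A$-genera}. Twisting by the Mishchenko bundles defines the relative assembly map
\[
\mu^\phi:\Kg_*(B\phi)\to \Kg_*(pt;\phi)\cong K_{*+1}(C_\phi),
\]
where $C_\phi$ is the mapping cone of the induced map of maximal group $C^*$-algebras. The homomorphism $\phi$ has the \emph{strong relative Novikov property} if $\mu^\phi$ is rationally injective.

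Two applications are given in \cite{DG}. First, $\mu^\phi$ annihilates the fundamental class of a spin manifold with a collared metric of positive scalar curvature \cite[Theorem 2]{DG} (see also \cite{CWY}). Second, the strong relative Novikov property implies homotopy invariance of the relative higher signatures \cite[Theorem 3]{DG}. That property is also what one needs to pass from the first result to the vanishing of \eqref{genera}. Deng, Tian, Xie and Yu \cite{DTXY} prove injectivity of the maximal relative assembly map under geometric hypotheses, including one on $\ker\phi$, and record the general case as open. Tian, Xie and Yu \cite{TXY} treat coarsely embeddable groups, with a different relative algebra as the target.

\subsubsection*{Positive scalar curvature for arbitrary groups}
Our first result shows that the fundamental class vanishes rationally before it is assembled, and that this is the only obstruction to positive scalar curvature in rational bordism.

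\begin{thm*}\label{pscthm}
Let $\phi$ be any homomorphism of discrete groups, let $W$ be a compact spin manifold with boundary, and let $(f,f_\partial)$ be as above. If $W$ has a collared metric of positive scalar curvature, then
\[
\int_W (f,f_\partial)^*\nu\wedge\widehat A(W)=0\qquad\text{for all }\nu\in H^*(B\phi).
\]
Conversely, if these numbers vanish, then a positive multiple of the class of $W$ in $\Omega^{\mathrm{spin}}_*(B\phi)$ has a representative with such a metric.
\end{thm*}

For closed manifolds this is a recent theorem of Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ2}. Their proof uses a nonlinear deformation of the metric, building on \cite{OAIpsc}. The relative statement cannot be obtained by applying the closed one to the boundary and to the double; see Example \ref{example}. Our proof leaves the metric fixed and also gives a new proof of the closed spin case.

\subsubsection*{Injectivity with $\ell^1$-coefficients}
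In Subsection \ref{indexsub} we attach to a cycle an index in the $K$-theory of a Banach algebra $\mathcal T_\phi$. This algebra is built from $\ell^1(\Gamma_1)$ and $\ell^1(\Gamma_2)$ and takes the place of the mapping cone. For closed manifolds the index comes from the usual $\ell^1$-higher index, as described in \cite{WXY}.

\begin{thm*}\label{injthm}
Let $\phi$ be any homomorphism of finitely generated groups. If the $\ell^1$-index of a cycle is torsion, then its class in $\Kg_*(B\phi)$ is torsion. In particular, the Bost assembly map $K_*(B\Gamma)\to K_*(\ell^1(\Gamma))$ is rationally injective for every discrete group $\Gamma$.
\end{thm*}

Theorem \ref{pscthm} follows from this and Kato's inequality (Subsection \ref{pscsub}). The vanishing of the $\ell^1$-index of a closed manifold of positive scalar curvature was asked about in \cite{WXY}, and the vanishing of simplicial norms in \cite{MWXYZ1} is a result of the same kind. We claim no novelty for the closed case of this step.

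The proof of Theorem \ref{injthm} adapts the method of OpenAI's proof of the $\ell^1$-Bass conjecture \cite{OAIBass}. From that paper we take the connection forms on timed cyclic words, the smooth summaries of probability measures, the telescoping over time scales, and the use of Hilbert--Schmidt bounds to control Pfaffians. There these tools show that certain traces vanish. Here they are applied to words of any holonomy, including the identity, in order to cut off relative group cocycles of arbitrary growth (Theorem \ref{formsthm}). We also give a summary whose derivative bound is independent of the radius and which does not enlarge the radius (Lemma \ref{smooth}). This allows all time scales to be treated alike. No result of \cite{OAIBass} or \cite{MWXYZ2} is used.

\subsubsection*{Failure for maximal completions}
The passage from $C^*$-algebras to $\ell^1$-algebras cannot be avoided.

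\begin{thm*}\label{counterthm}
Every finitely presented group $\Gamma_2$ is the image of a torsion-free hyperbolic group under a homomorphism $\phi$ for which the kernel of $\mu^\phi\otimes\Q$ contains a copy of $\bigoplus_{i\geq3}H_i(\Gamma_2;\Q)$. In particular, the strong relative Novikov property fails for a homomorphism onto $\Z^3$.
\end{thm*}

This answers the question in \cite{DTXY} negatively. The proof, in Section \ref{countersec}, is independent of the rest of the paper.

Two problems remain open. Theorem \ref{pscthm} is rational, whereas \cite{MWXYZ2} has an integral refinement for closed manifolds. Also, we do not prove the homotopy invariance of relative higher signatures, which would include the Novikov conjecture. We do not know whether the $\ell^1$-index of the signature operator is a homotopy invariant.

\subsection{Notation}
Unless stated otherwise, groups are finitely generated and carry a left-invariant word metric $d$. We write $|g|=d(1,g)$, and $B(x,r)$ denotes a closed ball. Generating sets are chosen so that $\phi$ does not increase length. The point mass at $x$ and the indicator function of a set $F$ are denoted by $\one_x$ and $\one_F$.

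Cohomology has complex coefficients. A class in $H^k(B\phi)$ is represented by a \emph{relative cocycle} $(c,c')$. This consists of invariant alternating functions $c$ on $\Gamma_2^{k+1}$ and $c'$ on $\Gamma_1^{k}$ with $\delta c=0$ and $\delta c'=\phi^*c$. The Whitney form of an alternating cochain $c$ is the form
\[
\widehat c=\sum_{x_0,\dots,x_k}c(x_0,\dots,x_k)\,\mu_{x_0}\,d\mu_{x_1}\wedge\dots\wedge d\mu_{x_k}
\]
on the space of finitely supported probability measures $\mu$. It is natural under push-forward of measures, and $d\widehat c=\widehat{\delta c}$.

\section{Differential forms on cyclic words}\label{formsec}

The goal of this section is Theorem \ref{formsthm}. It turns a relative cocycle into a pair of forms of high degree which is closed up to an exponentially small error. No index theory is involved. Until Subsection \ref{cutsub} we work with a single group $G$.

\subsection{Words, paths and forms}
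A \emph{word} of degree $n$ is a tuple $w=(g_0,\dots,g_n)\in G^{n+1}$. Its length is $|w|=\sum_l|g_l|$ and its \emph{holonomy} is $h=g_0\cdots g_n$. Its faces are
\[
d_lw=(g_0,\dots,g_lg_{l+1},\dots,g_n)\quad(l<n),\qquad d_nw=(g_ng_0,g_1,\dots,g_{n-1}).
\]
Put $x_l=g_0\cdots g_l$ and $\widetilde\Delta^n=\{\tau_0\leq\dots\leq\tau_n\leq\tau_0+1\}\subset\R^{n+1}$. We extend the indices to $\Z$ by $x_{l+n+1}=hx_l$ and $\tau_{l+n+1}=\tau_l+1$. A point $\tau\in\widetilde\Delta^n$ determines the path
\[
\gamma:\R\to G,\qquad \gamma(s)=x_l\quad\text{for }\tau_l\leq s<\tau_{l+1},
\]
which satisfies $\gamma(s+1)=h\gamma(s)$. The quotient of $\widetilde\Delta^n$ by the flow of $V=\sum_l\partial/\partial\tau_l$ is the simplex $\Delta^n$, with barycentric coordinates $t_l=\tau_{l+1}-\tau_l$.

\begin{define}
A \emph{cyclic form} is a family of smooth forms $\beta_w$ on the spaces $\widetilde\Delta^n$ with the following properties. It is invariant under the flow of $V$ and under the rotation
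\[
(g_0,\dots,g_n;\tau_0,\dots,\tau_n)\mapsto(g_1,\dots,g_n,g_0;\tau_1,\dots,\tau_n,\tau_0+1),
\]
and the restriction of $\beta_w$ to $\{t_l=0\}$ is $\beta_{d_lw}$. It is \emph{basic} if $\iota_V\beta=0$. A \emph{connection} is a cyclic $1$-form $\alpha$ with $\alpha(V)=1$.
\end{define}

A form that depends only on the path, invariantly under left translations and time shifts, is cyclic. The curvature $d\alpha$ of a connection is basic. We will use the connection $\alpha_0=\sum_lt_l\,d\tau_l$, whose curvature is
\[
\omega=\sum_ld\tau_{l+1}\wedge d\tau_l=-\sum_{l<l'}dt_l\wedge dt_{l'}.
\]
For a basic cyclic $n$-form $\beta$, set $I(\beta)(w)=\int_{\Delta^n}\beta_w$ on words of degree $n$. Rotation multiplies $I(\beta)$ by $(-1)^n$, so $I(\beta)$ is a cyclic cochain. With $b\Phi(w)=\sum_l(-1)^l\Phi(d_lw)$, Stokes' theorem gives
\begin{equation}\label{stokes}
I(d\beta)=bI(\beta).
\end{equation}
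Coefficients of forms are always taken in the basis given by the $d\tau_l$. In these coordinates $\Delta^n\cong\{\tau_0=0\}$ has volume $1/n!$.

Given $L\geq1$ and an integer $m$, we call a word \emph{short} if it has degree at most $m+1$ and $|w|\leq Lm$. Faces and rotations of short words are short. A quantity is \emph{polynomially bounded} if it is at most $Cm^C$, with $C$ independent of $m$, of the short word and of $\tau$.

Put $u_l=1+|g_l|$. For a $2$-form $\Omega=\sum_{l<l'}\Omega_{ll'}\,d\tau_l\wedge d\tau_{l'}$, let $\sigma(\Omega)=\sum_is_i^{2/3}$, where the $s_i$ are the singular values of the skew matrix $(\Omega_{ll'}/u_lu_{l'})$. We use two facts about Schatten classes \cite{McC}: the sum $\sum_is_i^{2/3}$ is subadditive, and
\begin{equation}\label{holder}
\sum_is_i(XYZ)^{2/3}\leq(\|X\|_2\|Y\|_2\|Z\|_2)^{2/3}
\end{equation}
for Hilbert--Schmidt operators. The matrix of $\omega$ has norm at most $2$, so $\sigma(\omega)\leq2^{2/3}(m+2)$ on short words.

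\begin{lemma}\label{pfaffian}
On a short word of degree $m$ or $m+1$, every coefficient of $\Omega^i$ is bounded by $i!\,(1+L)^{m+2}(\sigma(\Omega)/2i)^{3i/2}$.
\end{lemma}

\begin{proof}
A coefficient is $i!$ times a Pfaffian whose square is a principal minor of size $2i$. This minor is at most $\prod_lu_l^2$ times the product of the $2i$ largest $s_p$. By the inequality of arithmetic and geometric means, $\prod_lu_l\leq(1+L)^{m+2}$ and the product of the $s_p$ is at most $(\sigma(\Omega)/2i)^{3i}$.
\end{proof}

\subsection{Smoothing probability measures}
For $r\geq1$, put $\kappa(y,x)=\min\{1,(2-d(y,x)/r)_+\}$ and extend $\kappa$ bilinearly to finitely supported measures. The concentration of a probability measure $P$ is measured by
\[
\Theta(P)=\bigl(\max_y\kappa(y,P)-\tfrac45\bigr)_+.
\]
For a variation $\dot A$ of a positive measure $A$, we write $\|\dot A\|_A^2=\sum_{A_y>0}\dot A_y^2/A_y$. The important point in the next lemma is that $C_G$ does not depend on $r$.

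\begin{lemma}\label{smooth}
Let $r\geq1$ and $0<\epsilon\leq1/100$. To each finitely supported probability measure $P$ on $G$ one can assign, equivariantly, positive measures $A=A(P)$ and $Q=Q(P)$ of mass at most one such that:
\begin{enumerate}
\item $\sum_yA_y\,(\kappa(y,Q)-\frac45)\geq\Theta(P)-6\epsilon$.
\item $\kappa(y,Q)\leq\kappa(y,P)+\epsilon$ for all $y\in G$.
\item For $P$ supported in a given finite set, $A$ and $Q$ are supported in a fixed finite set and depend smoothly on $P$. In the direction $\dot P=\one_x-\one_{x'}$, the derivative of a vanishing coordinate is zero, and
\[
\|\dot A\|_A,\ \|\dot Q\|_Q\leq C_G\,\epsilon^{-2}d(x,x'),
\]
where $C_G$ depends only on $G$ and its metric.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, constants depend only on $G$. Write $E_y=\kappa(y,P)$. Then $0\leq E_y\leq1$, $\sum_yE_y\leq|B(1,2r)|\leq e^{Cr}$ and $|\dot E_y|\leq d(x,x')/r$.

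We first select a centre. Let $p$ be the least even integer above $C'r\epsilon^{-2}$, where $C'$ is a large constant. For $\theta\in\{\frac12,\frac45\}$, put
\[
S^\theta_y=\frac{E_y^p}{\theta^p+\sum_zE_z^p},\qquad E^\theta=\max\{\theta,\max_yE_y\}.
\]
The denominator is at least $(E^\theta)^p$. Hence
\begin{equation}\label{select}
S^\theta(\{y:E_y\leq E^\theta-\epsilon\})\leq2e^{Cr}(1-\epsilon)^{p-1}\leq\epsilon,
\end{equation}
and $S^\theta$ has mass at least $1-\epsilon$ when $E^\theta\geq\theta+\epsilon$. The numbers $(S^\theta_y)^{1/2}$ are coordinates of the normalization of the vector $(\theta^{p/2},(E_y^{p/2})_y)$. Therefore
\[
\|\dot S^\theta\|^2_{S^\theta}\leq p^2\max_y\dot E_y^2\,\frac{\sum_yE_y^{p-2}}{\theta^p+\sum_yE_y^p}\leq17\,\frac{p^2}{r^2}\,d(x,x')^2.
\]
For the last step, the terms with $E_y\geq\frac14$ contribute at most $16$ to the fraction, and the remaining terms sum to at most $e^{Cr}4^{3-p}\leq\theta^p$.

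Next we approximate $P$ near a given centre $z$. Let $\mathcal X=B(z,6r)\sqcup\{*\}$ and put $\kappa(y,*)=0$. On probability measures $Q$ on $\mathcal X$, consider the affine functions
\[
\kappa(y,Q)-E_y\quad(y\in B(z,8r)),\qquad E_y-\kappa(y,Q)\quad(y\in B(z,4r)).
\]
Write them as $(MQ-v)_\iota$, where only $v$ depends on $P$. With $N=C'r/\epsilon$, let $Q^z$ minimize
\[
\sum_{x\in\mathcal X}Q_x\log Q_x+\log\sum_\iota\exp\bigl(N(MQ-v)_\iota\bigr).
\]
The minimizer is interior and the Hessian there is positive definite, so $Q^z$ is smooth in $v$. Compare it with the measure that agrees with $P$ on $B(z,6r)$ and has its remaining mass at $*$. All the affine functions are nonpositive at that measure. It follows that $N\max_\iota(MQ^z-v)_\iota\leq\log|\mathcal X|+\log\#\{\iota\}\leq Cr$. Thus
\begin{equation}\label{predict}
\kappa(y,Q^z)\leq E_y+\epsilon\quad(y\in G),\qquad\kappa(y,Q^z)\geq E_y-\epsilon\quad(y\in B(z,4r)).
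\end{equation}
Let $Y$ be the probability vector proportional to $\exp(N(MQ^z-v))$. The vectors $\log Q^z+NM^TY$ and $\log Y-N(MQ^z-v)$ have constant entries. Differentiate them, pair with $\dot Q^z$ and $\dot Y$ respectively, and add. The mixed terms cancel, and we get
\[
\|\dot Q^z\|^2_{Q^z}+\|\dot Y\|_Y^2=-N\langle\dot Y,\dot v\rangle\leq N\|\dot Y\|_Y\|\dot v\|_\infty.
\]
Hence $\|\dot Q^z\|_{Q^z}\leq Nd(x,x')/r$.

Now set $A=S^{4/5}$ and $Q=\sum_zS^{1/2}_z\,Q^z|_G$. Property (2) follows from \eqref{predict}. The Cauchy--Schwarz inequality gives
\[
\|\dot Q\|_Q\leq\|\dot S^{1/2}\|_{S^{1/2}}+\max_z\|\dot Q^z\|_{Q^z},
\]
and (3) follows. For (1), call $y$ good if $E_y>\frac45+\Theta(P)-\epsilon$. If $y$ is good, then by \eqref{select} the measure $S^{1/2}$ gives mass at least $1-2\epsilon$ to points $z$ with $E_z>\frac12$. For such $z$, both $B(y,2r)$ and $B(z,2r)$ have $P$-mass above $\frac12$, so $d(y,z)\leq4r$. By \eqref{predict}, $\kappa(y,Q)\geq E_y-3\epsilon\geq\frac45+\Theta(P)-4\epsilon$. The points that are not good have $A$-mass at most $\epsilon$. If $\Theta(P)\geq\epsilon$, the good ones have $A$-mass at least $1-2\epsilon$. This gives (1) both when $\Theta(P)\geq\epsilon$ and when $\Theta(P)<\epsilon$.
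\end{proof}

\subsection{A one-form with small differential}
If the holonomy has finite order $o$, the \emph{occupation measure} of the path is
\[
\mu=\frac1o\int_0^o\one_{\gamma(s)}\,ds.
\]
It is constant along $V$, it commutes with homomorphisms, and $\|\partial\mu/\partial\tau_l\|_{\ell^1}\leq2$. We call the path \emph{$r$-concentrated} if its holonomy has finite order and $\mu(B(y,2r))>\frac45$ for some $y$.

\begin{prop}\label{oneform}
Let $L\geq1$ and $\eta'>0$. For every sufficiently large $r$, and then for all sufficiently large $m$, there is a cyclic $1$-form $\lambda$ on short words such that:
\begin{enumerate}
\item $\lambda(V)\geq1/10$ at every path that is not $r$-concentrated;
\item $\sigma(d\lambda)\leq\eta'm$;
\item the coefficients of $\lambda$, $d\lambda$ and $d(\lambda(V))$ are polynomially bounded.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a large number $n_1$, and put
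\[
n_{a+1}=n_a^{3/2},\qquad\epsilon_a=n_a^{-1/100},\qquad F_a=C_G\epsilon_a^{-2}.
\]
We require $7\sum_a\epsilon_a\leq1/20$, and one further lower bound on $n_1$ that appears below. Let $r\geq8n_1L$, $N=4|B(1,2r)|$ and $H=N!$. For $m\geq4n_1$, put $\ell_a=n_a/m$, and let $J$ be the last index with $\ell_J\leq\frac14$.

For $a\leq J$, let $\pi_a\leq1/\ell_a$ be a smooth probability density supported in $[-\ell_a,\ell_a]$. Let $\pi_{J+1}$ be the uniform density on $[-H/2,H/2]$. Put $\Pi_a=\pi_a*\dots*\pi_1$ and
\[
P_a(s)=\int_\R\Pi_a(s-s')\one_{\gamma(s')}\,ds'.
\]
These probability measures are smooth in $(s,\tau)$ and satisfy $P_a(s+1)=hP_a(s)$. Let $A_a(s)$ and $Q_a(s)$ be obtained from $P_a(s)$ by Lemma \ref{smooth} with $\epsilon=\epsilon_a$. The function $\xi_a(s)=\one_{[0,\infty)}(s)-\int_{-\infty}^s\pi_{a+1}$ is bounded by one and has compact support. Define
\[
\lambda_a=-\int_0^1\!\!\int_\R\xi_a(s-s')\,\kappa\bigl(A_a(s),dQ_a(s')\bigr)\,ds'\,ds,\qquad\lambda=\sum_{a=1}^J\lambda_a,
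\]
where $d$ acts on the variables $\tau$. The inner integral is $1$-periodic in $s$, so these forms are cyclic.

\emph{Proof of (1).} The field $V$ acts on $Q_a(s')$ as $-\partial_{s'}$. Integration by parts gives
\[
\lambda_a(V)=\int_0^1\kappa\bigl(A_a(s),\,Q_a(s)-(\pi_{a+1}*Q_a)(s)\bigr)\,ds.
\]
By Lemma \ref{smooth}(2), $\kappa(y,(\pi_{a+1}*Q_a)(s))\leq\kappa(y,P_{a+1}(s))+\epsilon_a$. With Lemma \ref{smooth}(1), this shows that the integrand is at least $\Theta(P_a(s))-\Theta(P_{a+1}(s))-7\epsilon_a$. Summing over $a$, we get
\begin{equation}\label{telescope}
\lambda(V)\geq\int_0^1\Theta(P_1(s))\,ds-\int_0^1\Theta(P_{J+1}(s))\,ds-\frac1{20}.
\end{equation}
The total length of the jumps of $\gamma$ in $[s-\ell_1,s+\ell_1]$ has mean $2\ell_1|w|\leq r/4$ over $s\in[0,1]$. So for a set of $s$ of measure at least $\frac34$, the measure $P_1(s)$ is supported in $B(\gamma(s),r)$. The first integral in \eqref{telescope} is therefore at least $3/20$.

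If $h$ has order at most $N$, then $h^H=1$ and $P_{J+1}(s)=\mu$. The second integral then vanishes unless the path is $r$-concentrated. If $h$ has order greater than $N$, possibly infinite, write $P_{J+1}(s)=H^{-1}\sum_{i=0}^{H-1}h^iP'$ with $P'$ a probability measure. Every atom is then at most $1/N+1/H\leq2/N$. Hence $\kappa(y,P_{J+1}(s))\leq\frac12$ for all $y$, and the second integral again vanishes.

\emph{Proof of (2).} Write $\partial_l=\partial/\partial\tau_l$. For $a\leq J$, the density $\Pi_a$ is bounded by $1/\ell_a$ and supported in $[-\frac12,\frac12]$, and
\[
\partial_lP_a(s)=\sum_{i\in\Z}\Pi_a(s-\tau_l-i)\,h^i(\one_{x_{l-1}}-\one_{x_l}).
\]
Lemma \ref{smooth}(3) gives $\int_0^1\|\partial_lA_a\|_{A_a}^2\,ds\leq F_a^2u_l^2/\ell_a$, and likewise for $Q_a$.

Let $\mathcal H_A$ be the $L^2$-space of the measure $A_a(s)\,ds$ on $[0,1]\times G$, and define $\mathcal H_Q$ in the same way. Let $U_A$ send the $l$-th basis vector of $\R^{n+1}$ to $u_l^{-1}\partial_l\log A_a\in\mathcal H_A$, and define $U_Q$ similarly. Then
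\[
\|U_A\|_2^2,\ \|U_Q\|_2^2\leq(m+2)F_a^2/\ell_a.
\]
The rescaled matrix of $d\lambda_a$ is $M^T-M$, where $M=U_A^*\mathcal BU_Q$ and $\mathcal B:\mathcal H_Q\to\mathcal H_A$ has the integral kernel
\[
\mathcal B((s,y),(s',x))=\sum_{i\in\Z}\xi_a(s-s'-i)\,\kappa(y,h^ix).
\]
Since $A_a(s)$ and $Q_a(s')$ have mass at most one, $\|\mathcal B\|_2^2\leq2\ell_{a+1}$ for $a<J$, and $\|\mathcal B\|_2\leq H+1$ for $a=J$. By \eqref{holder},
\[
\sigma(d\lambda_a)\leq Cm\,n_a^{-0.14}\quad(a<J),\qquad\sigma(d\lambda_J)\leq Cm\bigl(Hm^{1/2}n_J^{-0.96}\bigr)^{2/3},
\]
where $C$ depends only on $G$. We choose $n_1$ so that $C\sum_an_a^{-0.14}\leq\eta'/2$. Since $n_J>(m/4)^{2/3}$, the last bound is $o(m)$. This proves (2).

\emph{Proof of (3).} We have $|\lambda_a(\partial_l)|\leq(H+1)F_au_l$, because $\|\dot Q\|_{\ell^1}\leq\|\dot Q\|_Q$. The bound for $d\lambda$ follows from (2), and $d(\lambda(V))=-\iota_Vd\lambda$.
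\end{proof}

\subsection{Cutting off a relative cocycle}\label{cutsub}
We return to the homomorphism $\phi$. It sends short words to short words, so forms can be pulled back along it.

\begin{theorem}\label{formsthm}
Let $(c,c')$ be a relative cocycle of even degree $k\geq2$, let $L\geq1$ and let $\eta>0$. For all sufficiently large $m=k+2j$ there are basic cyclic forms $\beta$, of degree $m$ on short words in $\Gamma_2$, and $\beta'$, of degree $m-1$ on short words in $\Gamma_1$, with the following properties.
\begin{enumerate}
\item On words with trivial holonomy for which $\{x_l\}$ has diameter at most $L$, we have $\beta=\mu^*\widehat c\wedge\omega^j$ and $\beta'=\mu^*\widehat{c'}\wedge\omega^j$.
\item On words of degree $m$ and $m+1$, the coefficients of $\beta$ and $\beta'$ are bounded by $j!\,(10L)^m$.
\item On the same words, the coefficients of $d\beta$ and $\phi^*\beta-d\beta'$ are bounded by $j!\,\eta^m$.
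\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\eta'\leq1/40$ with $4L(20\eta')^{1/4}\leq\eta$. Apply Proposition \ref{oneform} to both groups with the same $r\geq L$, and call the resulting forms $\lambda^{(1)}$ and $\lambda^{(2)}$. We omit $\phi^*$ when an object defined for $\Gamma_2$ is used on words in $\Gamma_1$.

Choose smooth functions $\theta_1,\theta_2:[0,1]\to[0,1]$, where $\theta_1$ rises from $0$ to $1$ on $[0.7,0.8]$ and $\theta_2$ does so on $[0.6,0.7]$. For words in $\Gamma_a$ whose holonomy has finite order, put
\[
Z_a=\sum_x\mu_x\,\theta_a\bigl(\mu(B(x,4ar))\bigr),\qquad\rho_{a,x}=Z_a^{-1}\mu_x\,\theta_a\bigl(\mu(B(x,4ar))\bigr),
\]
the latter where $Z_a>0$. For holonomy of infinite order, put $Z_a=0$. The triangle inequality gives three facts.
\begin{itemize}
\item On $r$-concentrated paths, $Z_a>0.8$.
\item On words in $\Gamma_1$, if $Z_1>0$ then $Z_2>0.7$.
\item The probability measure $\rho_a$ and its derivatives are supported in a set of diameter at most $16r$. Where $Z_1>0$, this holds for $\phi_*\rho_1$ and $\rho_2$ together.
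\end{itemize}
Put $\mathsf C=\rho_2^*\widehat c$ where $Z_2>0$. Where $Z_1>0$, let $\rho^\varsigma=(1-\varsigma)\phi_*\rho_1+\varsigma\rho_2$ and
\[
\mathsf C'=\rho_1^*\widehat{c'}+\int_0^1\iota_{\partial_\varsigma}\bigl((\rho^\varsigma)^*\widehat c\,\bigr)\,d\varsigma.
\]
These are basic cyclic forms with $d\mathsf C=0$ and $d\mathsf C'=\mathsf C$. The cochains $c$ and $c'$ are bounded on tuples of diameter at most $16r$. Hence the coefficients of $\mathsf C$ on $\{Z_2\geq0.1\}$, and of $\mathsf C'$ on $\{Z_1\geq0.1\}$, are bounded independently of $m$. The same is true of $dZ_a$.

Let $\chi_a$ be a smooth function of $Z_a$ that rises from $0$ to $1$ on $[0.1,0.2]$. Let $\widetilde\chi_a$ be one that falls from $1$ to $0$ on $[0.3,0.4]$. We have $\lambda^{(a)}(V)\geq1/10$ on the support of $\widetilde\chi_a$, so we can define connections and their curvatures by
\[
\alpha_a=(1-\widetilde\chi_a)\,\alpha_0+\widetilde\chi_a\,\frac{\lambda^{(a)}}{\lambda^{(a)}(V)},\qquad\Omega_a=d\alpha_a\qquad(a=1,2).
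\]
On words in $\Gamma_1$, the basic form
\[
\mathsf T=j\,(\alpha_2-\alpha_1)\wedge\int_0^1\bigl((1-\varsigma)\Omega_1+\varsigma\Omega_2\bigr)^{j-1}d\varsigma
\]
satisfies $d\mathsf T=\Omega_2^j-\Omega_1^j$. We set
\[
\beta=\chi_2\,\mathsf C\wedge\Omega_2^j,\qquad\beta'=\chi_1\,\mathsf C'\wedge\Omega_1^j+\chi_2\,\mathsf C\wedge\mathsf T.
\]
On the words in (1) we have $Z_a=1$, $\rho_a=\mu$ and $\alpha_a=\alpha_0$, which proves (1). In general,
\begin{align}
d\beta&=d\chi_2\wedge\mathsf C\wedge\Omega_2^j,\label{errone}\\
\phi^*\beta-d\beta'&=(\chi_2-\chi_1)\,\mathsf C\wedge\Omega_1^j-d\chi_1\wedge\mathsf C'\wedge\Omega_1^j-d\chi_2\wedge\mathsf C\wedge\mathsf T.\label{errtwo}
\end{align}

Each $\Omega_a$ is the sum of $(1-\widetilde\chi_a)\omega+\widetilde\chi_a\,d\lambda^{(a)}/\lambda^{(a)}(V)$ and two decomposable $2$-forms with polynomially bounded coefficients. A decomposable $2$-form has square zero. So each of the forms in (2) and (3) is a bounded sum, integrated over $\varsigma$, of terms $\zeta\wedge\Omega^i$. Here $j-5\leq i\leq j$, the form $\zeta$ has bounded degree and polynomially bounded coefficients, and
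\[
\Omega=q_0\,\omega+q_1\,d\lambda^{(1)}+q_2\,d\lambda^{(2)},\qquad|q_0|\leq1,\quad|q_1|,|q_2|\leq10.
\]
Pulling back along $\phi$ does not increase $\sigma$. Hence $\sigma(\Omega)\leq2m$ for large $m$. Since $m/2\leq2i\leq m$, Lemma \ref{pfaffian} bounds the coefficients by $j!\,(6L)^m$ times a polynomial in $m$. This proves (2).

Now consider \eqref{errone} and \eqref{errtwo}. Terms containing $d\chi_2$ are supported where $Z_2\leq0.2$, and there $Z_1=0$. The other terms involve only $\Omega_1$ and are supported where $Z_1\leq0.2$. Thus $\widetilde\chi_a=1$ near the support of each term, for every $\Omega_a$ that occurs in it. It follows that $q_0=0$ and $\sigma(\Omega)\leq10\eta'm$. Lemma \ref{pfaffian} now gives the bound $j!\,(2L)^m(20\eta')^{m/4}\leq j!\,(\eta/2)^m$, times a polynomial in $m$. This proves (3).
\end{proof}

\section{The relative index with $\ell^1$-coefficients}

In this section we define the index, pair it with the forms of Section \ref{formsec}, and prove Theorems \ref{injthm} and \ref{pscthm}. Cycles are taken to be of pure dimension, which can be arranged by vector bundle modification. We assume that $\dim W$ is even. For odd-dimensional $W$, the index is by definition that of $W\times S^1$ for the homomorphism $\phi\times\mathrm{id}_\Z$. This replacement does not affect whether the class of the cycle is torsion.

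\subsection{The algebra and the index}\label{indexsub}
Fix a separable infinite-dimensional Hilbert space $\mathcal H$, and let $\N=\{0,1,\dots\}$.

\begin{define}
Let $\mathcal J_\phi$ be the set of pairs $T=(T_1,T_2)$ of functions on $\Z\times\Z\times\Gamma_1$ and on $\N\times\N\times\Gamma_2$, with values in the trace class operators on $\mathcal H$, that satisfy the following conditions for some $\Lambda$.
\begin{enumerate}
\item $T_1(i,i',g)$ depends only on $i-i'$ and $g$.
\item $T_a(i,i',g)=0$ when $|i-i'|+|g|>\Lambda$.
\item $T_2(i,i',g)=\sum_{\phi(g')=g}T_1(i,i',g')$ when $i\geq\Lambda$.
\end{enumerate}
We then say that $T$ has \emph{size} at most $\Lambda$. The product is matrix multiplication in $(i,i')$ and convolution in $g$. For $\epsilon\geq0$, put
\[
\|T\|_\epsilon=\max_{a=1,2}\ \sup_i\ \sum_{i',g}e^{\epsilon(|i-i'|+|g|)}\|T_a(i,i',g)\|.
\]
Let $\|T\|'_\epsilon$ be the same expression with trace norms. The Banach algebra $\mathcal T_\phi$ is the completion of $\mathcal J_\phi$ in $\|\cdot\|_0$.
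\end{define}

Size is subadditive under products, and $\|\cdot\|_\epsilon$ is submultiplicative. The algebra $\mathcal J_\phi$ is the pull-back along $\phi$ of a Toeplitz extension, just as the mapping cone is the pull-back of the cone extension.

Let $(W,E,(f,f_\partial))$ be a cycle, with a metric and connections of product type near the boundary. Put $X=W\cup([0,\infty)\times\partial W)$ and $Y=\R\times\partial W$, with cylinder coordinate $y$. Let $\widetilde X$ be the $\Gamma_2$-cover of $X$ and $\widetilde Y$ the $\Gamma_1$-cover of $Y$. Over $y\geq0$ we have $\widetilde X=\Gamma_2\times_{\Gamma_1}\widetilde Y$.

Choose smooth triangulations of $X$ and $Y$ that agree over $y\geq0$, with that of $Y$ invariant under unit translation. The \emph{level} of a vertex is $\lceil y\rceil$, and is $0$ for vertices in $W$. Choose a lift of each vertex, compatibly with the translation and with the identification over $y>0$. The translate by $g$ of the chosen lift of a vertex of level $i$ receives the \emph{label} $(i,g)$. For almost every point $x$, let $v(x)$ be the vertex at which $x$ has its largest barycentric coordinate. On a set of sufficiently small diameter, the values of $v$ span a simplex.

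In each of the two covers, let $F_i$ be the set of $x$ for which $v(x)$ has label $(i,1)$. Embed the spaces $L^2(F_i,S^\pm\otimes E)$ isometrically in $\mathcal H$, in the same way for all the $F_i$ in the cylinders. Let $D$ denote the twisted Dirac operator on either cover. If $u$ is a Schwartz function whose Fourier transform has compact support, then $u(D)$ is smoothing and has finite propagation. Its blocks $\one_{F_i}u(D)\,g\,\one_{F_{i'}}$ on the two covers therefore define an element of $M_2(\mathcal J_\phi)$.

Call such a function $\varphi$ \emph{admissible} if it is even and $\varphi(0)=1$. For $t>0$, evaluating at $x=tD$ with respect to $S^+\oplus S^-$ gives the idempotent
\begin{equation}\label{idem}
P_t=\begin{pmatrix}\varphi^2&\varphi(1-\varphi^2)/x\\ x\varphi&1-\varphi^2\end{pmatrix}=e+R_t,\qquad e=\begin{pmatrix}0&0\\0&1\end{pmatrix},\quad R_t\in M_2(\mathcal J_\phi).
\end{equation}

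\begin{define}
The \emph{$\ell^1$-index} of the cycle is $\ind=[P_1]-[e]\in K_0(\mathcal T_\phi)$.
\end{define}

The index does not depend on $\varphi$, since the admissible functions form a convex set. We regard the other choices as part of the cycle, and our results hold for all of them. We neither use nor verify that the index depends only on the class of the cycle.

\subsection{Pairing with idempotents}
A \emph{labelled word} is a word $(g_0,\dots,g_n)$ together with levels $i_0,\dots,i_n$. We think of $i_l$ as attached to the interval $[\tau_l,\tau_{l+1})$, so that the face $d_l$ deletes it. A function $\Xi$ on labelled words in $\Gamma_a$ is evaluated on matrices by
\[
\Xi(T^0,\dots,T^n)=\sum\Xi(i_0,\dots,i_n;g_0,\dots,g_n)\,\tr\prod_{l=0}^nT^l_a(i_{l-1},i_l,g_l),\qquad i_{-1}=i_n.
\]
Under this rule $b$ becomes the Hochschild coboundary.

Let $\beta$ and $\beta'$ be as in Theorem \ref{formsthm}. Let $\psi$ be the indicator function of the levels $i>m^4$, and put $\bar\psi=\sum_lt_l\psi(i_l)$. On short labelled words, define
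\[
\Xi_2=I\bigl((1-\bar\psi)\beta\bigr),\qquad\Xi_1=-I(d\bar\psi\wedge\beta'),\qquad\Upsilon=I(d\bar\psi\wedge\beta),
\]
and extend these functions by zero to all other words. They are cyclic cochains of degrees $m$, $m$ and $m+1$.

The cochain $\Xi_2$ vanishes unless some level is at most $m^4$. The cochains $\Xi_1$ and $\Upsilon$ vanish unless $\psi$ takes both values on the levels. Let $\Xi$ be a cochain of degree $n$ with the first support property in $\Gamma_2$, or with the second in either group. If $|\Xi|\leq Me^{\epsilon|w|}$ with $\epsilon>0$, then
\begin{equation}\label{sumbound}
|\Xi(T^0,\dots,T^n)|\leq C_\epsilon(n+1)\,m^4\,M\,\|T^0\|'_\epsilon\prod_{l\geq1}\|T^l\|_\epsilon.
\end{equation}
In the first case, start the summation at a level that is at most $m^4$. In the second, start at a step from a level $i\leq m^4$ to a level above $m^4$. This step gains a factor $e^{-\epsilon(m^4-i)}$, which is summable in $i$. The trace norm can be placed on any one factor.

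Let $p$ be an idempotent such that $\|p-e\|'_\epsilon<\infty$, where $e$ is a scalar idempotent. We put
\[
\mathcal I(p)=\Xi_1(p,\dots,p)+\Xi_2(p,\dots,p).
\]
The term containing only $e$ is zero, because the cochains vanish on constant paths with constant level. In particular $\mathcal I(e)=0$. Along a path of idempotents we have $\dot p=[[\dot p,p],p]$. Since $m$ is even,
\begin{equation}\label{homotopy}
\frac d{ds}\,\Xi_a(p,\dots,p)=(m+1)\,b\Xi_a([\dot p,p],p,\dots,p).
\end{equation}

We will use the localized index theorem of Connes and Moscovici \cite[Theorem 3.9]{CM}. For twisted Dirac operators it reads as follows. Let $M$ be a closed even-dimensional spin$^c$-manifold and let $z$ be a smooth alternating Alexander--Spanier cocycle of even degree $k$. Then, for small $t$,
\begin{equation}\label{CMformula}
\int_{M^{k+1}}z(y_0,\dots,y_k)\,\tr\bigl(R_t(y_0,y_1)\cdots R_t(y_k,y_0)\bigr)=c_k\int_M[z]\wedge\ch(E)\wedge\Td(M),
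\end{equation}
where $c_k\neq0$ depends only on $k$ and $\dim M$.

\begin{lemma}\label{local}
Let $(c,c')$ represent $\nu\in H^k(B\phi)$. There are constants $L_0$ and $t_*>0$ such that, for $L\geq L_0$ and all large $m$,
\[
\mathcal I(P_{t_*/m})=\pm c_k\,\frac{k!}{(k/2)!}\,\frac{(m/2)!}{m!}\int_W(f,f_\partial)^*\nu\wedge\ch(E)\wedge\Td(W).
\]
\end{lemma}

\begin{proof}
Put $t=t_*/m$. The propagation of $P_t$ is $O(t)$. Expand the traces as integrals over chains of points in the covers. If $t_*$ is small, each chain that contributes is closed, lies in an evenly covered ball, and is sent by $v$ into a single simplex. For $L$ large, the corresponding word is short and Theorem \ref{formsthm}(1) applies to it.

The labels turn $c$ and $c'$ into simplicial cochains on $X$ and on its end, and turn $\psi$ into a piecewise linear function $\bar\psi$. The piecewise polynomial form
\[
\zeta=(1-\bar\psi)\,\widehat c-d\bar\psi\wedge\widehat{c'}
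\]
is closed and compactly supported, and it represents $(f,f_\partial)^*\nu$ in $H^k_c(X)=H^k(W,\partial W)$. By finite propagation we may replace $X$ by a closed manifold $M$, the double of a long compact piece. We extend $\zeta$ by zero. Then
\begin{equation}\label{localsum}
\mathcal I(P_t)=\sum_{v_0,\dots,v_m}\Bigl(\int_{\Delta^m}\zeta_v\wedge\omega^j\Bigr)\tr\bigl(\one_{v_0}P_t\,\one_{v_1}P_t\cdots\one_{v_m}P_t\bigr).
\end{equation}
Here $\one_{v_l}$ is the indicator function of $\{x:v(x)=v_l\}$, and $\zeta_v$ is the pull-back of $\zeta$ under the affine map with vertices $v_0,\dots,v_m$.

Exact forms contribute nothing to \eqref{localsum}. Indeed, by \eqref{stokes} their contribution is $b\Phi(P_t,\dots,P_t)=\Phi(P_t,\dots,P_t)$ for a cyclic cochain $\Phi$ of odd degree, and this vanishes by cyclicity. By the simplicial de Rham theorem, we may therefore replace $\zeta$ by the Whitney form of a simplicial cocycle $z$. Then
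\[
\zeta_v=\sum_{|\mathsf I|=k+1}z(v_{\mathsf I})\,\mathsf W_{\mathsf I},\qquad\mathsf W_{\mathsf I}=k!\,\iota_{\mathcal E}\,dt_{\mathsf I},\qquad\mathcal E=\sum_lt_l\frac{\partial}{\partial t_l},
\]
where $\mathsf I$ runs over increasing index sets. For fixed $\mathsf I$, sum over the vertices outside $\mathsf I$ and use $P_t^2=P_t$. The result is
\begin{equation}\label{lowpair}
\sum_{v_0,\dots,v_k}z(v_0,\dots,v_k)\,\tr(\one_{v_0}P_t\cdots\one_{v_k}P_t),
\end{equation}
which does not depend on $\mathsf I$. So \eqref{localsum} is \eqref{lowpair} multiplied by $\int_{\Delta^m}\omega^j\wedge\sum_{\mathsf I}\mathsf W_{\mathsf I}$.

Write $k=2q$. We have $\sum_{|\mathsf I|=2q+1}dt_{\mathsf I}=(\sum_ldt_l)\wedge(\sum_{l<l'}dt_l\wedge dt_{l'})^q/q!$. Contracting with $\mathcal E$ and restricting to the simplex gives $\sum_{\mathsf I}\mathsf W_{\mathsf I}=(k!/q!)(-\omega)^q$. The same identity in top degree gives $\int_{\Delta^m}(-\omega)^{m/2}=(m/2)!/m!$. This accounts for the factorials in the statement.

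Finally, $P_t$ can be replaced by $R_t$ in \eqref{lowpair}, since $z$ is alternating. Replacing the functions $\one_v$ by a smooth partition of unity changes the Alexander--Spanier cocycle by a Borel coboundary, which again contributes nothing. The argument for \eqref{homotopy} shows that the sum is unchanged when $t$ is decreased. The lemma now follows from \eqref{CMformula}.
\end{proof}

\subsection{Rational injectivity}

\begin{proof}[Proof of Theorem \ref{injthm}]
After replacing $E$ by a multiple, we may assume that the index is zero. We must show that \eqref{genera} vanishes. Since $H^0(B\phi)=0$ and $\dim W$ is even, we may assume that $\nu$ has even degree $k\geq2$.

\emph{A path with exponential decay.} After stabilization, $P_1$ is joined to $e$ by a path of idempotents over the unitization of $\mathcal T_\phi$. Conjugating by scalar matrices, we can make its scalar part constant. Approximate it by a piecewise linear path $y_s$ with the same endpoints, such that $y_s-e$ has entries in $\mathcal J_\phi$ and $\|y_s^2-y_s\|_0\leq1/10$. The sizes are bounded, so $\|y_s^2-y_s\|_\epsilon\leq1/8$ for some $\epsilon>0$. The binomial series
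\begin{equation}\label{series}
p_s=\tfrac12+(y_s-\tfrac12)\bigl(1+4(y_s^2-y_s)\bigr)^{-1/2}
\end{equation}
defines a piecewise smooth path of idempotents from $P_1$ to $e$. The norms $\|p_s-e\|'_\epsilon$ and $\|\dot p_s\|'_\epsilon$ are bounded.

We precede this path by $P_t$, for $t_*/m\leq t\leq1$. These idempotents have bounded size and bounded operator norm, so $\|P_t\|_\epsilon$ is bounded independently of $m$. Local elliptic estimates give $\|\dot P_t\|'_\epsilon=O(t^{-C})$, which is polynomial in $m$. Let $C_1$ be a bound for $\|p\|_\epsilon$ along the whole path, independent of $m$. We now choose $\eta=1/(2C_1)$, and then $L\geq L_0$ with $10Le^{-\epsilon L}\leq\eta$. We use Theorem \ref{formsthm} with these values.

\emph{The coboundaries.} On short words, \eqref{stokes} gives
\[
b\Xi_2+\Upsilon=I\bigl((1-\bar\psi)\,d\beta\bigr),\qquad b\Xi_1-\phi^*\Upsilon=I\bigl(d\bar\psi\wedge(d\beta'-\phi^*\beta)\bigr).
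\]
These are bounded by $2\eta^mj!/m!$, by Theorem \ref{formsthm}(3). On words with $|w|>Lm$, the left-hand sides are bounded by $m^3(10L)^mj!/m!$, by Theorem \ref{formsthm}(2). By the choice of $L$, on all labelled words we have
\[
|b\Xi_2+\Upsilon|,\ |b\Xi_1-\phi^*\Upsilon|\leq m^3\,\frac{j!}{m!}\,\eta^me^{\epsilon|w|}.
\]
By \eqref{sumbound}, the contribution of these two cochains to the integral of \eqref{homotopy} along the path is at most $Cm^C(\eta C_1)^mj!/m!$.

\emph{Comparing the two groups.} What remains of $d\mathcal I(p)/ds$ is $m+1$ times
\begin{equation}\label{mismatch}
\phi^*\Upsilon([\dot p,p],p,\dots,p)-\Upsilon([\dot p,p],p,\dots,p).
\end{equation}
The first term uses the $\Gamma_1$-components and the second uses the $\Gamma_2$-components. Suppose that all arguments have size at most $\Lambda$, with $(m+3)\Lambda\leq m^4$. Then only levels $i\geq\Lambda$ occur, and the two terms are equal. For large $m$ this applies to the idempotents $P_t$.

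For $p_s$, truncate the series \eqref{series} after $m^2$ terms. The truncations of $p_s$ and $[\dot p_s,p_s]$ have size $O(m^2)$, and they differ from the originals by $O(m^22^{-m^2})$ in $\|\cdot\|'_\epsilon$. We also have $|\Upsilon|\leq2(10L)^mj!/m!$. So \eqref{sumbound} bounds \eqref{mismatch} by $C^m2^{-m^2}j!/m!$.

Integrating from $P_{t_*/m}$ to $e$, we obtain
\[
\frac{m!}{j!}\,|\mathcal I(P_{t_*/m})|\leq Cm^C2^{-m}+C^m2^{-m^2}\longrightarrow0.
\]
Since $(m/2)!\geq j!$, Lemma \ref{local} shows that \eqref{genera} vanishes. This proves the first assertion.

For the second, we may assume that $\Gamma$ is finitely generated, as both sides commute with directed unions. Taking the product with a circle reduces us to even degree. Apply the first assertion to $\phi:1\to\Gamma$ and a closed cycle. Its index is the image of its Bost index under the inclusion of the corner $\ell^1(\Gamma,\mathbb K(\mathcal H))\subset\mathcal T_\phi$. So if the Bost index is torsion, then \eqref{genera} vanishes for every $\nu$ of positive degree. The remaining number is the Fredholm index, which is the image of the Bost index under the augmentation.
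\end{proof}

\subsection{An application to positive scalar curvature}\label{pscsub}

\begin{prop}\label{kato}
Let $W$ be a spin manifold with a collared metric of positive scalar curvature, and let $E$ be the trivial line bundle. Then $\ind=0$ in $K_0(\mathcal T_\phi)$.
\end{prop}

\begin{proof}
Both covers are complete, have bounded geometry, and have scalar curvature at least some $s_0>0$. Let $p_T$ be the heat kernel on functions. The Lichnerowicz formula and the domination of semigroups given by Kato's inequality \cite{HSU,Gun} yield
\[
|e^{-TD^2}(x,x')|\leq e^{-s_0T/4}\,p_T(x,x').
\]
The number of sets $gF_{i'}$ that meet a ball grows at most exponentially with its radius. Hence the Gaussian upper bound for $p_1$ \cite{LY} gives
\[
\int\sup_{x\in F_i}p_1(x,x')\,dx'\leq C,\qquad\sum_{i',g}\ \sup_{x'\in gF_{i'}}p_1(x,x')\leq C,
\]
uniformly in $i$ and in $x$ respectively. Write $p_T=p_1*p_{T-2}*p_1$, and use that $p_{T-2}$ has mass at most one. We get $\|e^{-TD^2}\|_0\leq Ce^{-s_0T/4}$ for $T>2$. Fix $T$ so that this is at most $\frac14$.

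Finite propagation speed and the same growth bound give
\[
\|u(D)\|_0\leq C\int_\R|\widehat u(\xi)|\,e^{C|\xi|}\,d\xi.
\]
Cutting off the Fourier transform of $e^{-Tx^2}$ far away and normalizing, we obtain an admissible $\varphi_0$ with $\|\varphi_0(D)\|_0\leq\frac12$. Use $\varphi=\varphi_0^N$ in \eqref{idem}. Up to sign, the entries of $R_1$ are
\[
\varphi_0^{2N},\qquad(x\varphi_0)\,\varphi_0^{N-1},\qquad\frac{\varphi_0(1-\varphi_0)}{x}\,\varphi_0^{N-1}\sum_{i<2N}\varphi_0^i,
\]
evaluated at $D$. They tend to zero in $\|\cdot\|_0$ as $N\to\infty$. Sufficiently close idempotents in a Banach algebra are similar, so $[P_1]=[e]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pscthm}]
Since $W$ is compact, $(f,f_\partial)$ factors up to homotopy through a homomorphism between finitely generated subgroups. If $\dim W$ is odd, we pass to $W\times S^1$ with the product metric. The vanishing then follows from Proposition \ref{kato} and Theorem \ref{injthm}.

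The converse is a standard bordism argument. Choose framed manifolds with boundary $V_i$ that represent a homogeneous basis of $H_*(B\phi;\Q)$. A positive multiple of the class of $W$ is a finite sum $\sum_i[V_i\times N_i]$, where the $N_i$ are closed spin manifolds. Its relative higher $\widehat A$-genera are the numbers $\sum_i\widehat A(N_i)\langle\nu,[V_i]\rangle$. If these vanish, then $\widehat A(N_i)=0$ for every $i$. By \cite[Corollary B]{GL}, after passing to a further multiple, each $N_i$ is spin bordant to a manifold that is empty or has positive scalar curvature. Shrinking this factor gives a collared metric of positive scalar curvature on each product.
\end{proof}

\section{The maximal relative assembly map}\label{countersec}

We now return to maximal group $C^*$-algebras and prove Theorem \ref{counterthm}. The point is that a kernel with property (T) makes $\phi$ split at the level of $C^*$-algebras, even when it is far from surjective in homology.

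\begin{lemma}\label{split}
Suppose that $\phi$ is surjective and that $N=\ker\phi$ has property (T). Then $\mu^\phi$ vanishes on the image of the natural map $r:\Kg_*(B\Gamma_2)\to\Kg_*(B\phi)$.
\end{lemma}

\begin{proof}
By \cite{AW}, there is a projection $p\in C^*_{\max}(N)\subseteq C^*_{\max}(\Gamma_1)$ that acts in every unitary representation as the projection onto the $N$-invariant vectors. It is central because $N$ is normal, and $\phi(p)=1$. Hence $\phi(g)\mapsto pg$ extends to a $*$-homomorphism $C^*_{\max}(\Gamma_2)\to C^*_{\max}(\Gamma_1)$ that is a right inverse of $\phi$. So $\phi_*$ is surjective in $K$-theory.

By \cite[Subsection 3.3]{DG}, the assembly maps intertwine the long exact sequences of $B\phi$ and of $\phi$. In particular, $\mu^\phi\circ r$ factors through $K_*(C^*_{\max}(\Gamma_2))\to\Kg_*(pt;\phi)$. This last map is zero by exactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counterthm}]
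By the Rips construction of Ollivier and Wise \cite[Theorem 1.1]{OW}, there is an exact sequence $1\to N\to\Gamma_1\to\Gamma_2\to1$ in which $N$ has property (T) and $\Gamma_1$ has a finite graphical $\frac16$ small cancellation presentation. Such a group is torsion-free and hyperbolic, and has a finite $2$-dimensional classifying space \cite{Oll}. Thus $H_i(\Gamma_2;\Q)\to H_i(B\phi;\Q)$ is injective for $i\geq3$. Under the Chern character, these subspaces lie in the image of $r\otimes\Q$, and Lemma \ref{split} applies.
\end{proof}

\begin{ex}\label{example}
Take $\phi:\Gamma_1\to\Z^3$ as above, and let $M$ be the product of $T^3$ with a $K3$ surface. By general position, we can embed the $2$-complex $B\Gamma_1$ in $M$ so that the embedding induces $\phi$. Let $U$ be a regular neighbourhood of it, and put $W=M\setminus U^\circ$. Then $\pi_1(\partial W)\to\pi_1(W)$ is $\phi$, and by excision the class of $W$ in $\Kg_*(B\phi)$ is $r[M]$.

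By Lemma \ref{split}, the obstruction of \cite{CWY,DG} vanishes for $W$. The higher $\widehat A$-genera of $\partial W$ vanish, because it bounds $U$ over $B\Gamma_1$. Those of the double of $W$ vanish as well, because it has fundamental group $\Z^3$ and bounds over $T^3$. However, the generator of $H^3(T^3)$ lifts to $H^3(B\phi)$, and the resulting relative higher $\widehat A$-genus of $W$ is $\widehat A(K3)=\pm2$. By Theorem \ref{pscthm}, $W$ has no collared metric of positive scalar curvature.
\end{ex}

\begin{thebibliography}{99}
\bibitem{AW} C. A. Akemann and M. E. Walter, {\it Unbounded negative definite functions}, Canad. J. Math. 33 (1981), 862--871.
\bibitem{CWY} S. Chang, S. Weinberger and G. Yu, {\it Positive scalar curvature and a new index theory for noncompact manifolds}, arXiv:1506.03859.
\bibitem{CM} A. Connes and H. Moscovici, {\it Cyclic cohomology, the Novikov conjecture and hyperbolic groups}, Topology 29 (1990), 345--388.
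\bibitem{DG} R. J. Deeley and M. Goffeng, {\it Relative geometric assembly and mapping cones, Part I: The geometric model and applications}, arXiv:1507.01735.
\bibitem{DTXY} J. Deng, G. Tian, Z. Xie and G. Yu, {\it $K$-theory of relative group $C^*$-algebras and the relative Novikov conjecture}, arXiv:2110.10859.
\bibitem{GL} M. Gromov and H. B. Lawson, {\it The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. (2) 111 (1980), 423--434.
\bibitem{Gun} B. G\"uneysu, {\it Covariant Schr\"odinger semigroups on Riemannian manifolds}, Birkh\"auser, 2017.
\bibitem{HSU} H. Hess, R. Schrader and D. A. Uhlenbrock, {\it Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds}, J. Differential Geom. 15 (1980), 27--37.
\bibitem{Kub} Y. Kubota, {\it The relative Mishchenko--Fomenko higher index and almost flat bundles I}, arXiv:1807.03181.
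\bibitem{LY} P. Li and S.-T. Yau, {\it On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.
\bibitem{MWXYZ1} Q. Ma, J. Wang, Z. Xie, G. Yu and B. Zhu, {\it Gromov's simplicial volume vanishing conjecture for positive scalar curvature}, arXiv:2606.29135.
\bibitem{MWXYZ2} Q. Ma, J. Wang, Z. Xie, G. Yu and B. Zhu, {\it Positive scalar curvature and higher $\widehat A$-genera}, arXiv:2612.11678.
\bibitem{McC} C. A. McCarthy, {\it $c_p$}, Israel J. Math. 5 (1967), 249--271.
\bibitem{Oll} Y. Ollivier, {\it On a small cancellation theorem of Gromov}, Bull. Belg. Math. Soc. Simon Stevin 13 (2006), 75--89.
\bibitem{OW} Y. Ollivier and D. T. Wise, {\it Kazhdan groups with infinite outer automorphism group}, Trans. Amer. Math. Soc. 359 (2007), 1959--1976.
\bibitem{OAIpsc} OpenAI, {\it Positive scalar curvature forces rational inessentiality}, preprint, September 2026, github.com/openai/math.
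\bibitem{OAIBass} OpenAI, {\it The $\ell^1$-Bass conjecture for discrete groups}, preprint, October 2026, github.com/openai/math.
\bibitem{TXY} G. Tian, Z. Xie and G. Yu, {\it Strong relative Novikov conjecture for coarsely embeddable groups}, arXiv:2310.00379.
\bibitem{WXY} J. Wang, Z. Xie and G. Yu, {\it $l^1$-higher index, $l^1$-higher rho invariant and cyclic cohomology}, arXiv:2206.09913.
\end{thebibliography}
\end{document}
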